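\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{The Paulsen Problem via the Second Derivative Test}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hamilton and Moitra used Barthe's theorem on radial isotropic position to show that every $\epsilon$-nearly equal norm Parseval frame in $\R^d$ lies within squared distance $20\epsilon d^2$ of an equal norm Parseval frame. We give a short, self-contained proof that needs only calculus and the spectral theorem: minimize the squared distance plus a penalty, and test the minimizer against rotations in a plane. The same argument gives the bound $40\epsilon d$, which is optimal up to the constant.
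\end{abstract}

\section{Introduction}

The Paulsen problem asks whether an approximate solution to two basic equations of frame theory must be close to an exact one. We write a sequence $v_1,\dots,v_n\in\R^d$ as the $d\times n$ matrix $V$ with these columns. Throughout, $n\ge d$, since otherwise there are no exact solutions.

\begin{definition}
We call $V$ a \emph{Parseval frame} if $VV^T=I$, and an \emph{equal norm Parseval frame} if also $\|v_i\|^2=d/n$ for all $i$. We call it an \emph{$\epsilon$-nearly equal norm Parseval frame} if
\[
(1-\epsilon)I\preceq VV^T\preceq(1+\epsilon)I
\quad\text{and}\quad
(1-\epsilon)\frac dn\le\|v_i\|^2\le(1+\epsilon)\frac dn\ \text{ for all } i.
\]
\end{definition}

Distances are measured in the Frobenius norm, so that $\dist^2(V,W)=\sum_i\|v_i-w_i\|^2$.

\begin{question}
How far can an $\epsilon$-nearly equal norm Parseval frame be from the nearest equal norm Parseval frame, in terms of $\epsilon$ and $d$ alone?
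\end{question}

The first estimates \cite{BC,CFM} depended on $n$. Kwok, Lau, Lee and Ramachandran \cite{KLLR} removed this dependence, bounding the squared distance by $O(\epsilon d^{13/2})$. Hamilton and Moitra \cite{HM} then obtained $20\epsilon d^2$ by a much shorter argument. They perturb the vectors into general position, invoke a theorem of Barthe \cite{B} to put them in radial isotropic position, and control the movement by majorization and a transportation distance. We prove their theorem without any of these tools, and in a stronger form:

\begin{theorem}[Main]\label{thm:main}
For every $\epsilon$-nearly equal norm Parseval frame $V$ in $\R^d$ there is an equal norm Parseval frame $W$ in $\R^d$ with $\dist^2(V,W)\le 40\epsilon d$ if $d\ge2$, and $\dist^2(V,W)\le\epsilon$ if $d=1$. In particular, for every $d$,
\[
\dist^2(V,W)\le 20\epsilon d^2 .
\]
\end{theorem}

Examples in \cite{CC} show that the order $\epsilon d$ cannot be improved. Ramachandran \cite{R} reached this order when $n\ge Cd$ and either $n\le e^{d/C}$ or $\epsilon\le 1/(Cd)$, for an absolute constant $C$. Ramachandran and Lau \cite[Section 7]{RL} have announced it without restrictions, though to our knowledge their proof has not appeared. For complex frames, Mixon, Needham and Shonkwiler \cite{MNS} recently gave a short proof of the bound $3\epsilon d$. It relies on rotating the phases of the columns and on multiplication by $\sqrt{-1}$, and as they point out, it does not apply to real frames.

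Our idea is to let $W$ minimize, over all Parseval frames, the squared distance to $V$ plus a penalty for unequal norms. Such a $W$ is automatically close to $V$, so we need only show that its norms are exactly equal. Suppose they are not. We take a unit vector $x$ in the row space of $W$ and rotate it toward a unit vector $y$ in the kernel. To second order, this moves squared norm from the columns on which $x$ is concentrated to those on which $y$ is concentrated. It is an improvement if $x$ favors long columns, $y$ favors short ones, and the two overlap little. Averaging over a suitable orthonormal basis shows that such a pair exists, which contradicts minimality.

\subsection*{Connections to Frame Potentials and Variational Principles}

Our penalty is a power of the \emph{frame energy} of Bodmann and Casazza \cite{BC}, and the reduction to Parseval frames is also theirs. The use of a second order perturbation to rule out bad local minima goes back to Benedetto and Fickus \cite{BF}. Caine, Needham and Shonkwiler \cite{CNS} prove a result of that kind for a potential that extends the frame energy. Lemma~\ref{lem:key} below can be read as a quantitative result of the same kind, in which the minimizer is tethered to $V$. Adding a distance term to produce a nearby point that nearly satisfies the derivative tests is the method behind the variational principles of Ekeland \cite{E} and of Borwein and Preiss \cite{BP}. We do not need any of these results as a black box.

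\section{Penalized Minimizers and the Proof}

We begin with the quantity to be penalized.

\begin{definition}
The \emph{imbalance} of a Parseval frame $W$ is
\[
\sigma(W)=\Big(\frac1n\sum_{i=1}^n e_i^2\Big)^{1/2},\qquad\text{where } e_i=\|w_i\|^2-\frac dn .
\]
\end{definition}

Note that $\sum_ie_i=0$, and that $\sigma(W)=0$ exactly when $W$ is an equal norm Parseval frame. Lemma~\ref{lem:parseval} will show that for $d\ge2$, every Parseval frame $U$ is within squared distance $16n\sigma(U)$ of an equal norm Parseval frame. The main theorem is a routine consequence.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d=1$, let $w_i=\pm1/\sqrt n$ have the sign of $v_i$. Then $(v_i-w_i)^2\le|v_i^2-w_i^2|\le\epsilon/n$, as required. Now let $d\ge2$.

If $\epsilon>1/10$, take any equal norm Parseval frame $W$ (one exists by Lemma~\ref{lem:parseval}). Replacing $W$ by $-W$ if necessary, we have $\tr(VW^T)\ge0$, so $\dist^2(V,W)\le(1+\epsilon)d+d\le21\epsilon d$.

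If $\epsilon\le1/10$, put $S=VV^T$ and $U=S^{-1/2}V$. Then $U$ is a Parseval frame, and
\[
\dist^2(V,U)=\tr\big((S^{1/2}-I)^2\big)\le\epsilon^2d\le\epsilon d/10 .
\]
Each $\|u_i\|^2=v_i^TS^{-1}v_i$ lies between $\frac{1-\epsilon}{1+\epsilon}\cdot\frac dn$ and $\frac{1+\epsilon}{1-\epsilon}\cdot\frac dn$, so $16n\sigma(U)\le\frac{32\epsilon d}{1-\epsilon}\le36\epsilon d$. Lemma~\ref{lem:parseval} and the triangle inequality give an equal norm Parseval frame $W$ with $\dist^2(V,W)\le(6+1/\sqrt{10})^2\epsilon d\le40\epsilon d$.
\end{proof}

\begin{lemma}\label{lem:parseval}
If $d\ge2$ and $V$ is a Parseval frame, then there is an equal norm Parseval frame $W$ with $\dist^2(V,W)\le16n\sigma(V)$.
\end{lemma}

\begin{proof}
We may assume $\sigma(V)>0$. Then $n>d$, because a square Parseval frame is an orthogonal matrix. Put $R=16n\sigma(V)$, and let $W$ minimize
\[
\Phi(X)=\dist^2(V,X)+R\Big(\frac{\sigma(X)}{\sigma(V)}\Big)^{1/3}
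\]
over the compact set of Parseval frames $X$. Write $\sigma=\sigma(W)$ and $t=(\sigma/\sigma(V))^{1/3}$. Since $\Phi(W)\le\Phi(V)=R$, we have $\dist^2(V,W)\le R(1-t)$. It remains to show that $\sigma=0$.

Suppose $\sigma>0$. The second term of $\Phi$ is a concave function of $n\sigma(X)^2$, namely a multiple of its sixth root. Its slope at $X=W$ is
\[
\frac{Rt}{6n\sigma^2}=\frac1{2\mu},\qquad\text{where }\mu=\frac{3\sigma t^2}{16}.
\]
Replacing this term by its tangent line can only increase $\Phi$, and it leaves $\Phi(W)$ unchanged. Hence $W$ also minimizes $n\sigma(X)^2+2\mu\dist^2(V,X)$, so Lemma~\ref{lem:key} below applies. Into its conclusion we substitute
\[
\mu^2\dist^2(V,W)\le\mu^2R(1-t)=\frac9{16}\,n\sigma^3t(1-t)
\quad\text{and}\quad
\frac n{d(n-d)}=\frac1d+\frac1{n-d}\le\frac32 .
\]
After dividing by $\sigma^3/16$, we get $16\le6t^2+54t(1-t)$. This is impossible, because the maximum of the right side is $243/16<16$.
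\end{proof}

\begin{lemma}\label{lem:key}
Let $n>d$ and $\mu>0$, and let $V$ be a Parseval frame. If $W$ minimizes
$\Psi(X)=n\sigma(X)^2+2\mu\dist^2(V,X)$ over all Parseval frames, then $\sigma=\sigma(W)$ satisfies
\[
\sigma^3\le2\mu\sigma^2+\frac{4\mu^2\dist^2(V,W)}{d(n-d)} .
\]
\end{lemma}

\begin{proof}
We may assume $\sigma>2\mu$. Write $D=\dist^2(V,W)$ and $N=d(n-d)$, and let $E$ be the diagonal matrix with entries $e_i=\|w_i\|^2-d/n$. A unit vector $z\in\R^n$ defines a probability distribution $(z_i^2)$ on the indices. Under it, $e_i$ has mean and variance
\[
m_z=z^TEz,\qquad s_z^2=\sum_iz_i^2(e_i-m_z)^2=\|Ez-m_zz\|^2 .
\]
By the spectral theorem, we can choose orthonormal bases $A$ of the row space of $W$ and $B$ of its kernel, each diagonalizing the restriction of the form $z^TEz$ to that subspace. Together they form an orthonormal basis of $\R^n$. Below, $x$ ranges over $A$ and $y$ over $B$, so there are $N$ pairs $(x,y)$. In Claim~\ref{claim:tests} we check that the first and second derivative tests read
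\begin{equation}\label{eq:tests}
x^TEy=\mu\langle Wx,Vy\rangle
\qquad\text{and}\qquad
m_x-m_y\le\mu+2\sum_ix_i^2y_i^2 .
\end{equation}

The first test makes the variances small. Indeed, $Ex-m_xx$ is orthogonal to $A$, the vector $Ey-m_yy$ is orthogonal to $B$, and the vectors $Wx$ form an orthonormal basis of $\R^d$. Therefore
\[
s_x^2=\mu^2\sum_y\langle V^TWx,y\rangle^2\le\mu^2,
\qquad
s_y^2=\mu^2\sum_x\langle Wx,Vy\rangle^2=\mu^2\|Vy\|^2\le\mu^2 .
\]
Since $Wy=0$, we also get $\sum_xs_x^2=\sum_ys_y^2=\mu^2\sum_y\|(V-W)y\|^2\le\mu^2D$. We now estimate the gaps $g_{xy}=(m_x-m_y)_+$ from both sides, where $a_+=\max(a,0)$.

\medskip\noindent\emph{Lower bound.}
Draw $i$ from $(x_i^2)$ and, independently, $j$ from $(y_j^2)$. Then $Z=e_i-e_j$ has mean at most $g_{xy}$ and variance at most $2\mu^2$. Thus $\mathbb E[Z_+^2]\le\mathbb E[(Z-\mathbb EZ+g_{xy})^2]\le g_{xy}^2+2\mu^2$. Summing over all pairs, and using $\sum_xx_i^2=\|w_i\|^2$ and $\sum_yy_j^2=1-\|w_j\|^2\ge0$, we get
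\begin{equation}\label{eq:lower}
\begin{split}
\sum_{x,y}(g_{xy}^2+2\mu^2)&\ge\sum_{i,j}\Big(\frac dn+e_i\Big)\Big(1-\frac dn-e_j\Big)(e_i-e_j)_+^2\\
&\ge\frac dn\Big(1-\frac dn\Big)\sum_{i,j}(e_i-e_j)_+^2=N\sigma^2 .
\end{split}
\end{equation}
The second inequality drops $e_i$ and then $-e_j$ from the weights. Both steps are valid because $\sum_ke_kf(e_k)=\sum_ke_k(f(e_k)-f(0))\ge0$ for any nondecreasing $f$.

\medskip\noindent\emph{Upper bound.}
For fixed $i$, the numbers $z_i^2$ with $z\in A\cup B$ also form a probability distribution. Under it, the variance of $m_z$ is the sum of $z_i^2(z'_i)^2(m_z-m_{z'})^2$ over unordered pairs $\{z,z'\}$. A variance is at most the mean squared deviation from any constant, so
\[
\sum_{x,y}g_{xy}^2\,x_i^2y_i^2\le\sum_{z\in A\cup B}z_i^2(m_z-e_i)^2 .
\]
Summed over $i$, the right side is $\sum_zs_z^2\le2\mu^2D$. So multiplying the second test in \eqref{eq:tests} by $g_{xy}^2$ and summing gives
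\begin{equation}\label{eq:upper}
\sum_{x,y}g_{xy}^3\le\mu\sum_{x,y}g_{xy}^2+4\mu^2D .
\end{equation}

To finish, the AM--GM inequality $3\sigma g^2\le\sigma^3+2g^3$ turns \eqref{eq:upper} into $(3\sigma-2\mu)\sum_{x,y}g_{xy}^2\le N\sigma^3+8\mu^2D$. By \eqref{eq:lower},
\[
\sigma^3+\frac{8\mu^2D}N\ge(3\sigma-2\mu)(\sigma^2-2\mu^2)=3\sigma^3-4\mu\sigma^2+2\mu(\sigma-\mu)(\sigma-2\mu).
\]
The last term is positive, and dropping it proves the lemma.
\end{proof}

\begin{claim}\label{claim:tests}
In the setting of Lemma~\ref{lem:key}, the relations \eqref{eq:tests} hold for every unit vector $x$ in the row space of $W$ and every unit vector $y$ in its kernel.
\end{claim}

\begin{proof}
Let $u=Wx$, a unit vector with $W^Tu=x$. Put $x(\theta)=x\cos\theta+y\sin\theta$ and $W(\theta)=W+u(x(\theta)-x)^T$. In orthonormal coordinates on $\R^d$ whose first axis is $u$, the first row of $W$ is $x^T$, and we have simply replaced it by $x(\theta)^T$. The rows remain orthonormal, so $W(\theta)$ is a Parseval frame. Moreover $e_i$ becomes
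\[
e_i+x_i(\theta)^2-x_i^2=e_i+2\theta x_iy_i+\theta^2(y_i^2-x_i^2)+O(\theta^3),
\]
and $\dist^2(V,W(\theta))$ is a constant minus $2\langle u,Vx(\theta)\rangle$. Hence
\begin{multline*}
\Psi(W(\theta))-\Psi(W)=4\theta\big(x^TEy-\mu\langle u,Vy\rangle\big)\\
+2\theta^2\Big(2\sum_ix_i^2y_i^2-(m_x-m_y)+\mu\langle u,Vx\rangle\Big)+O(\theta^3).
\end{multline*}
By minimality, the coefficient of $\theta$ is zero and the coefficient of $\theta^2$ is nonnegative. Since $\langle u,Vx\rangle\le1$, this gives \eqref{eq:tests}.
\end{proof}

\section{A Bound for the Projection Problem}

Cahill and Casazza \cite{CC} showed that the Paulsen problem is equivalent, up to constants, to a question about projections with nearly constant diagonal. Lemma~\ref{lem:parseval} answers that question directly.

\begin{corollary}
Let $P$ be an orthogonal projection of rank $d$ on $\R^n$ with $|P_{ii}-d/n|\le\epsilon d/n$ for all $i$. Then there is an orthogonal projection $Q$ of rank $d$ with $Q_{ii}=d/n$ for all $i$ and $\|P-Q\|_F^2\le32\epsilon d$.
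\end{corollary}

\begin{proof}
Write $P=V^TV$ for a Parseval frame $V$, so that $\|v_i\|^2=P_{ii}$ and $n\sigma(V)\le\epsilon d$. By Lemma~\ref{lem:parseval}, or by Theorem~\ref{thm:main} if $d=1$, there is an equal norm Parseval frame $W$ with $\dist^2(V,W)\le16\epsilon d$. Take $Q=W^TW$. Since $W(I-Q)=0$,
\[
\|P-Q\|_F^2=2\tr\big(P(I-Q)\big)=2\|(V-W)(I-Q)\|_F^2\le32\epsilon d. \qedhere
\]
\end{proof}

Our argument establishes existence only. Hamilton and Moitra \cite{HM} also give an efficient algorithm that attains their bound to any desired precision, and we make no such claim for the linear bound.

\end{document}
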